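\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\src}{\mathsf{s}}
\newcommand{\snk}{\mathsf{t}}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\In}{in}
\DeclareMathOperator{\Out}{out}

\begin{document}
\title{An Asynchronous Bregman Primal-Dual Algorithm for\\ Linear Programming with Relative Error in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
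\maketitle

\begin{abstract}
Linear programs with nonnegative coefficients can be solved up to a multiplicative error in nearly linear time. We extend this to programs with coefficients of both signs. For a staircase program with $N$ nonzero entries and any number $k$ of stages, each with nonnegative input and output matrices, we compute exactly feasible primal and dual solutions whose values are within a factor $1+\eps$, using $\tO(k^2N/\eps)$ arithmetic operations. The bound is polynomial in the number of stages and does not depend on the sizes of the coefficients. For a system $Ax\le b$, $x\ge0$ with no sign structure at all, we find in $\tO(N/\eps)$ operations either a solution with componentwise relative backward error $\eps$ or a certificate that there is no solution in a given ball. The radius of the ball and an additional absolute tolerance enter only through a logarithm. Both results come from one deterministic algorithm for symmetric games, built on the Burg entropy, in which every coordinate is updated on its own clock.
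\end{abstract}

\noindent\textbf{Key words.} Linear programming; staircase programs; packing and covering; width independence; componentwise backward error; Bregman divergence; nearly linear time.

\smallskip
\noindent\textbf{AMS subject classifications.} 90C05, 68W25, 65K05, 91A05.

\section{Introduction}

\subsection{Problem Statement and Algorithm}
We consider the pair of linear programs
\begin{align}
&\max\{c^\top x:\ Ax\le b,\ x\ge0\},\tag{$\mathscr P$}\label{P}\\
&\min\{b^\top y:\ A^\top y\ge c,\ y\ge0\}.\tag{$\mathscr D$}\label{D}
\end{align}
If $A$, $b$ and $c$ are nonnegative, these are a packing and a covering program. They can then be solved within a factor $1+\eps$ in time nearly linear in the number of nonzero entries, whatever the sizes of these entries. Such algorithms are called \emph{width-independent}. We ask what remains true when $A$ has entries of both signs. The basic example is the multi-period production model of von Neumann and Dantzig \cite{vN45,Dan55}, that is, the \emph{staircase program}
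\begin{equation}\label{stair}
\max\Big\{\sum_{t=1}^k c_t^\top x_t:\ \ A_1x_1\le b_1,\quad A_tx_t\le b_t+B_{t-1}x_{t-1}\ \ (2\le t\le k),\quad x\ge0\Big\}
\end{equation}
with nonnegative $A_t,B_t,b_t,c_t$. Each activity may consume several goods and produce several others, so a solution need not decompose into paths.

We reduce this program, and general ones as well, to the following problem on the simplex $\Sigma^n=\{z\in\R^n_+:\|z\|_1=1\}$:
\begin{equation}\tag{$\mathscr S$}\label{S}
\text{find } z\in\Sigma^n\ \text{ such that }\quad M^\top z\le(1+\eps)Mz+\delta\one .
\end{equation}
The only standing hypothesis is
\begin{equation}\tag{$\mathbf H$}\label{H}
M\in[0,1]^{n\times n},\qquad \eps,\delta\in(0,1].
\end{equation}
For $\eps=\delta=0$, problem \eqref{S} would ask for an optimal strategy in the symmetric game with matrix $M-M^\top$, so a solution always exists. We want a running time that is linear in $1/\eps$ and logarithmic in $1/\delta$. Each inequality then holds with a small relative error even when both of its sides are tiny.

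Call the indices $v\in\{1,\dots,n\}$ \emph{nodes}, and call two nodes \emph{neighbors} if $M_{uv}+M_{vu}>0$. Put
\[
G=(1+\eps)M-M^\top,\qquad H=(1+\eps)M+M^\top .
\]
Algorithm~1 maintains a positive vector $z$, piecewise constant in a time variable $t$, together with its integral $Z$ and a vector of slacks $Q$ that moves with velocity $Gz$. It is written for matrices in which each node has at most four neighbors. Section~\ref{sec:degree} reduces every matrix to this case. The parameters $\theta_0$ and $R$ are fixed in Section~\ref{sec:assumptions}.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1:} Asynchronous Bregman primal-dual method.

\smallskip
Set $t=0$. For every node $v$, set $Q_v=z_v=1$, $Z_v=0$, $\theta_v=\theta_0$, a deadline $t_v=0$ and a counter $m_v=0$. Create an empty first-in first-out queue. Then repeat:
\begin{enumerate}[label=\arabic*.,leftmargin=2em,itemsep=2pt]
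\item If the queue is empty, append to it a node $v$ with the smallest deadline and advance the time:
\[
Q\leftarrow Q+(t_v-t)Gz,\qquad Z\leftarrow Z+(t_v-t)z,\qquad t\leftarrow t_v .
\]
\item Remove the first node $v$ from the queue. If $Q_v\ge R$, return $Z/\|Z\|_1$.
\item If $t=t_v$, set $\theta_v\leftarrow\min\{2\theta_v,\theta_0\}$. Otherwise set $\theta_v\leftarrow\theta_v/2$.
\item Set $Q_v\leftarrow\max\{Q_v,1\}$, and then
\[
\tau=\frac{\theta_vQ_v}{(Hz)_v},\qquad z_v\leftarrow\frac1{Q_v+\tau(Gz)_v},\qquad t_v\leftarrow t+\tau,\qquad m_v\leftarrow0 .
\]
\item For each neighbor $u$ of $v$, increase $m_u$ by one. If $m_u\ge16$ and $u$ is not in the queue, append $u$.
\end{enumerate}
\end{minipage}}
\end{center}

The algorithm follows the flow $\dot Q=Gz$, $z_v=1/Q_v$. Along this flow,
\[
\frac{d}{dt}\sum_v\log Q_v=\eps\,z^\top Mz,\qquad \sum_v\Big|\frac{d}{dt}\log Q_v\Big|\le3\,z^\top Mz .
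\]
Hence the total movement of the logarithms of all coordinates is $O(\eps^{-1}n\log R)$ until some slack reaches $R$. Some coordinates may move far more than others, so a common step size is too expensive. Our task is to spend only a constant number of updates per unit of movement, without losing the small gain $\eps\,z^\top Mz$ to discretization errors.

\subsection{Contribution and Prior Work}
Let $N$ be the number of nonzero entries plus the number of rows and columns. The notation $\tO$ hides logarithmic factors. Theorem~\ref{thm:main} solves \eqref{S} deterministically with
\[
O\Big(\frac N\eps\,\log^2N\,\log\frac N{\eps\delta}\Big)
\]
arithmetic operations. It has two main consequences.
\begin{enumerate}[label=(\roman*)]
\item The staircase program \eqref{stair}, and more generally every program with $b,c\ge0$ whose sign pattern is acyclic of depth $k$, has a width-independent approximation scheme that uses $\tO(k^2N/\eps)$ operations. It returns exactly feasible primal and dual solutions (Theorem~\ref{thm:acyclic}). The number of stages is part of the input, and the exponents of the hidden logarithms do not depend on it.
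\item For an arbitrary real matrix $A$, a point $x\ge0$ with $Ax-b\le\eps(|A|x+|b|)+\delta\one$, or a certificate that no solution lies in a given ball, can be found with $\tO(N/\eps)$ operations (Theorem~\ref{thm:general}). Apart from $\delta$, this is the componentwise backward error of Oettli and Prager \cite{OP64}.
\end{enumerate}

Width-independent algorithms begin with Luby and Nisan \cite{LN93}. For pure packing and covering programs, the cost $\tO(N/\eps)$ was reached by randomized coordinate methods \cite{AO19,WRM16} and, recently, by a deterministic parallel method of Diakonikolas and Kornowski \cite{DK26}. This is the case $k=1$ of (i), where we gain nothing. Young \cite{You01,You14} treated mixed packing and covering systems, in which every inequality still has a constant on one side, with cost $O(\eps^{-2}N\log N)$. For that class, the later bounds known to us keep a term of order $\eps^{-2}$ or worse \cite{CQ18,Kol26}, or pay for the rate $1/\eps$ with a factor of the width \cite{BSW19}. The earlier method of \cite{BI06} pays for it with a power of the dimension. Facility location has variables on both sides of its constraints, and Young \cite{You14} gave a separate algorithm for it with cost $O(\eps^{-2}N\log N)$. Mixed systems and facility location are both special instances of depth two.

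Beyond such families, one has had to use general methods. Interior point algorithms \cite{CLS21} reach high accuracy, but not in nearly linear time on general sparse inputs. First-order methods \cite{Nem04,She17} have cheap iterations, but their number is polynomial in the ratio between a norm of the solution and an \emph{absolute} accuracy. This ratio can be exponential in $k$ for \eqref{stair}. The exact algorithms of \cite{CEPVW20} for multistage stochastic programs need matrices of small treedepth. We know of no earlier algorithm with cost $N\cdot\operatorname{poly}(k,\log N,1/\eps)$ for \eqref{stair}, and of none in nearly linear time for (ii), even for constant $\eps$.

The proof draws on several known ideas. Reducing games and linear programs to skew-symmetric systems goes back to \cite{GKT50,GT56}, and solving such systems by a differential equation to \cite{BvN50}. The prediction in line~4 is an optimistic step in the sense of \cite{Pop80,RS13}. Paying for prediction errors with the movement of the other players is the argument of \cite{RS13,SALS15}, and optimistic steps were combined with the logarithmic barrier in \cite{WL18,FAL22}. Absorbing a bilinear coupling directly into Bregman divergences, with no strong convexity of the entropy, is a technique of \cite{SMF21,CST21}. Increments sized by the current slacks and lazy updates appear in \cite{GK07,KY14,You14}, and local clocks appear in asynchronous integrators for mechanics \cite{LMOW03}. What we add is the movement bound above for problem \eqref{S}, and the rule of lines 3 and 5. That rule keeps the optimistic analysis valid when neighboring clocks run at arbitrarily different, changing speeds.

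Our algorithm is sequential, and we make no claim about parallel depth. We have not tried to optimize the constants, which are large.

\subsection{Paper Organization}
Section~\ref{sec:prelim} fixes notation and proves a scalar inequality for the Burg entropy. Section~\ref{sec:est} lists the assumptions under which Algorithm~1 is analyzed and proves the energy estimate, Lemma~\ref{lem:energy}. Section~\ref{sec:conv} deduces the complexity of \eqref{S}, first for bounded degree and then for all matrices. Section~\ref{sec:app} treats staircase programs and general programs. The appendix deals with degenerate instances and with rounding.

\section{Notations and preliminary facts}\label{sec:prelim}

\subsection{Basic notation}
Inequalities, absolute values, and positive and negative parts are taken entrywise, so that $A=A^+-A^-$ and $|A|=A^++A^-$. The vector of ones is $\one$. A nonnegative square matrix $M$ is identified with the weighted digraph that has an arc $u\to v$ of weight $M_{uv}$ whenever $M_{uv}>0$. We write
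\[
\In_v(z)=(M^\top z)_v=\sum_{u\to v}M_{uv}z_u,\qquad \Out_v(z)=(Mz)_v=\sum_{v\to w}M_{vw}z_w .
\]
An \emph{operation} is an arithmetic operation or a comparison. Proposition~\ref{prop:round} shows that numbers of logarithmic length suffice for \eqref{S}.

\subsection{Bregman divergence notation}
The Bregman divergence of the Burg entropy $-\log$ is $D(p,q)=p/q-1-\log(p/q)$. The new value of $z_v$ in line~4 minimizes $\zeta\mapsto\tau(Gz)_v\,\zeta+D(\zeta,1/Q_v)$, so it is a Bregman proximal step. For $q'=q(1+\alpha)$ and $p=q(1+\beta)$, the three-point identity \cite{CT93} takes the form
\[
D(q,p)-D(q',p)=\log(1+\alpha)-\frac{\alpha}{1+\beta}.
\]
Below, $\beta$ is a predicted relative change and $\alpha$ is the actual one. The next lemma bounds this quantity when only a fraction $\varphi$ of the planned time has passed.

\begin{lemma}\label{lem:scalar}
Let $|\beta|,|e|\le10^{-2}$, $\varphi\in[0,1]$ and $\alpha=\varphi\beta+e$. Then
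\[
\log(1+\alpha)-\frac\alpha{1+\beta}\ \ge\ \frac{\varphi\beta^2}3-2|e|\,(|\beta|+|e|).
\]
\end{lemma}
\begin{proof}
The function $g(x)=\log(1+x)-x/(1+\beta)$ is concave, with $g(0)=0$ and $g(\beta)=\int_0^\beta x(1+x)^{-2}dx\ge\beta^2/3$. Hence $g(\varphi\beta)\ge\varphi\beta^2/3$. For $x$ between $\varphi\beta$ and $\alpha$,
\[
|g'(x)|=\frac{|\beta-x|}{(1+x)(1+\beta)}\le2(|\beta|+|e|).\qedhere
\]
\end{proof}

\subsection{Notation for the steps}
Each execution of line~4 \emph{starts a step} of the node $v$, and this step ends when the next step of $v$ starts. Several starts may share the same value of $t$. They are still ordered by the execution, and the word ``during'' refers to that order. A step is \emph{completed} if it ends at its deadline and \emph{interrupted} if it ends earlier. A completed step with $\theta_v=\theta_0$ is \emph{full}. Every node starts its first step at time $0$, with $\theta_v=\theta_0$.

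We analyze the run up to an arbitrary execution of line~2. Let $T$ be the time at that point and $S$ the number of steps started so far. The steps in progress, at most $n$ of them, are cut off there and called \emph{unfinished}. Sums over steps include them. For a step $\sigma$ of a node $v$, we use the following quantities.
\begin{itemize}[itemsep=2pt]
\item $Q_\sigma\ge1$, $\theta_\sigma$ and $\tau_\sigma$ are the values of $Q_v$, $\theta_v$ and $\tau$ used in line~4, and $\iota_\sigma=(Gz)_v/(Hz)_v\in[-1,1]$ is evaluated at the same moment.
\item $\beta_\sigma=\theta_\sigma\iota_\sigma$. Thus $z_v=1/(Q_\sigma(1+\beta_\sigma))$ during $\sigma$.
\item The step lasts for a time $\varphi_\sigma\tau_\sigma$ with $\varphi_\sigma\in[0,1]$. At its end, before the next maximum with $1$ is taken, the slack is $Q_\sigma(1+\alpha_\sigma)$. The prediction error is $e_\sigma=\alpha_\sigma-\varphi_\sigma\beta_\sigma$.
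\item $j_\sigma$ is the absolute change of $\log z_v$ at the start of $\sigma$. The sum of $j_{\sigma'}$ over all steps $\sigma'$ that neighbors of $v$ start during $\sigma$ is $J_\sigma$.
\end{itemize}
The preceding step of $v$ is $\sigma^-$. If there is none, then $\alpha_{\sigma^-}$, $\beta_{\sigma^-}$ and $e_{\sigma^-}$ mean zero.

\section{Main assumptions and estimations}\label{sec:est}

\subsection{Main assumptions}\label{sec:assumptions}
Throughout this section we assume \eqref{H} and the following.
\begin{enumerate}[label=($\mathbf A_{\arabic*}$)]
\item\label{A1} The diagonal of $M$ is zero, and every node has at least one and at most four neighbors.
\item\label{A2} The parameters are $\theta_0=2^{-15}$ and $R=\big(200n/(\theta_0\eps\delta)\big)^2$.
\end{enumerate}

\begin{remark}
By \ref{A1}, the numbers $(Gz)_v$ and $(Hz)_v$ depend only on the neighbors of $v$, and $(Hz)_v>0$ whenever $z>0$. This assumption is removed in Theorem~\ref{thm:main}. No relation between the step lengths of neighboring nodes is assumed.
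\end{remark}

\subsection{Main estimations}
The first lemma shows that interruptions increase the number of steps by at most a constant factor.

\begin{lemma}\label{lem:count}
During any step of a node, its neighbors start at most $20$ steps in total. If $S_{\rm full}$ is the number of full steps, then $S\le2(n+S_{\rm full})$.
\end{lemma}
\begin{proof}
After the sixteenth such start, the node is in the queue. Each of its at most four neighbors occurs at most once ahead of it, and later entries go behind it. This proves the first claim.

Let $I$ be the number of interrupted steps. Each of them contains at least $16$ starts of neighbors, and each start is counted in this way at most four times. So $I\le S/4$. The integer $\log_2(\theta_0/\theta_v)$ is initially zero and is never negative. It increases by one after an interrupted step of $v$, and decreases by one after a completed step of $v$ that is not full. There are therefore at most $I$ steps of the latter kind. Hence $S\le n+S_{\rm full}+2I\le n+S_{\rm full}+S/2$.
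\end{proof}

\begin{lemma}\label{lem:local}
The vectors $Q$ and $z$ stay positive. Every step $\sigma$ satisfies
\begin{gather}
J_\sigma\le10^{-2},\qquad |e_\sigma|\le2\theta_0J_\sigma,\qquad|\alpha_\sigma|\le2\theta_0,\label{eq:e}\\
j_\sigma\le2\big(|e_{\sigma^-}|+2|\beta_{\sigma^-}|+|\beta_\sigma|\big)\le8\theta_0 .\label{eq:j}
\end{gather}
If $\sigma$ is not the first step of its node, then
\begin{equation}\label{eq:beta}
|\beta_\sigma|\le\frac{\theta_\sigma}{\theta_{\sigma^-}}\,|\beta_{\sigma^-}|+\theta_0J_{\sigma^-}.
\end{equation}
\end{lemma}
\begin{proof}
The vector $z$ stays positive because $Q_\sigma\ge1$ and $|\beta_\sigma|\le\theta_0$. We prove \eqref{eq:e} and \eqref{eq:j} by induction along the execution. Suppose that \eqref{eq:j} holds for all steps started so far, and let $\sigma$ be a step of $v$, possibly cut off at the present moment. By Lemma~\ref{lem:count}, $J_\sigma\le160\theta_0\le10^{-2}$.

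Let $z^0$ be the value of $z$ at the start of $\sigma$. During $\sigma$, every neighbor $u$ satisfies $|\log(z_u/z^0_u)|\le J_\sigma$. Since $|G|\le H$,
\[
|(Gz)_v-(Gz^0)_v|\le(\exp(J_\sigma)-1)(Hz^0)_v\le2J_\sigma(Hz^0)_v .
\]
Integrate over the time $\varphi_\sigma\tau_\sigma=\varphi_\sigma\theta_\sigma Q_\sigma/(Hz^0)_v$ and divide by $Q_\sigma$. This gives $|e_\sigma|\le2\theta_\sigma J_\sigma\le\theta_0$, and so $|\alpha_\sigma|\le2\theta_0$. In particular $Q_v$ stays positive.

Now let $\sigma$ be the next step to start. If it is the first step of its node, then $j_\sigma=|\log(1+\beta_\sigma)|\le2|\beta_\sigma|$. Otherwise $Q_\sigma=\max\{1,Q_{\sigma^-}(1+\alpha_{\sigma^-})\}$ with $Q_{\sigma^-}\ge1$, so that $|\log(Q_\sigma/Q_{\sigma^-})|\le|\log(1+\alpha_{\sigma^-})|$. Therefore
\[
j_\sigma\le|\log(1+\alpha_{\sigma^-})|+|\log(1+\beta_{\sigma^-})|+|\log(1+\beta_\sigma)|\le2\big(|\alpha_{\sigma^-}|+|\beta_{\sigma^-}|+|\beta_\sigma|\big).
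\]
This gives \eqref{eq:j} and completes the induction.

It remains to prove \eqref{eq:beta}. If $v$ has no incoming arc or no outgoing arc, then $(Gz)_v/(Hz)_v$ is constant. Otherwise
\[
\frac{(Gz)_v}{(Hz)_v}=\tanh\Big(\frac12\log\frac{(1+\eps)\Out_v(z)}{\In_v(z)}\Big).
\]
Each of $\log\Out_v(z)$ and $\log\In_v(z)$ changes by at most $J_{\sigma^-}$ during $\sigma^-$. In both cases $|\iota_\sigma-\iota_{\sigma^-}|\le J_{\sigma^-}$, and \eqref{eq:beta} follows.
\end{proof}

By Lemma~\ref{lem:scalar}, a step that is interrupted early earns almost nothing, although it changes $z_v$ and disturbs its neighbors. The next lemma shows that the completed steps control all the others. This is the purpose of the halving in line~3. Put
\[
\mathcal B=\sum_\sigma\beta_\sigma^2,\qquad\mathcal B_{\rm c}=\sum_{\sigma\text{ completed}}\beta_\sigma^2,\qquad\mathcal E=\sum_\sigma e_\sigma^2 .
\]

\begin{lemma}\label{lem:sums}
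We have $\mathcal E\le2^{-16}\mathcal B$ and $\mathcal B\le n+20\,\mathcal B_{\rm c}$.
\end{lemma}
\begin{proof}
Let $\mathcal J=\sum_\sigma j_\sigma^2$. Each $J_\sigma$ is a sum of at most $20$ terms $j_{\sigma'}$, and each $j_{\sigma'}$ occurs in at most four of these sums. By the Cauchy--Schwarz inequality, $\sum_\sigma J_\sigma^2\le80\mathcal J$. Hence $\mathcal E\le320\theta_0^2\mathcal J$ by \eqref{eq:e}. By \eqref{eq:j}, $j_\sigma^2\le24(e_{\sigma^-}^2+\beta_{\sigma^-}^2+\beta_\sigma^2)$, and so
\begin{equation}\label{eq:J}
\mathcal J\le24\,\mathcal E+48\,\mathcal B\le7680\,\theta_0^2\mathcal J+48\,\mathcal B .
\end{equation}
It follows that $\mathcal J\le50\mathcal B$. Then $\sum_\sigma J_\sigma^2\le4000\mathcal B$ and $\mathcal E\le16000\theta_0^2\mathcal B\le2^{-16}\mathcal B$.

The ratio $\theta_\sigma/\theta_{\sigma^-}$ equals $1/2$ if $\sigma^-$ was interrupted, and is at most $2$ if $\sigma^-$ was completed. Squaring \eqref{eq:beta} gives, in these two cases,
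\[
\beta_\sigma^2\le\tfrac12\beta_{\sigma^-}^2+2\theta_0^2J_{\sigma^-}^2\qquad\text{and}\qquad\beta_\sigma^2\le8\beta_{\sigma^-}^2+2\theta_0^2J_{\sigma^-}^2 .
\]
The first steps contribute at most $n\theta_0^2$ to $\mathcal B$. Since $8000\theta_0^2\le1/10$, summing yields
\begin{equation}\label{eq:B}
\mathcal B\le n\theta_0^2+\tfrac12\mathcal B+8\,\mathcal B_{\rm c}+\tfrac1{10}\mathcal B ,
\end{equation}
which implies the second claim.
\end{proof}

\begin{lemma}[Energy estimate]\label{lem:energy}
We have
\[
\eps\int_0^Tz^\top Mz\,dt\ \le\ n+\sum_v\log Q_v(T).
\]
\end{lemma}
\begin{proof}
During a step $\sigma$ of $v$, the coordinate $z_v$ is constant and $\dot Q_v=(Gz)_v$. So the integral of $z_v(Gz)_v$ over $\sigma$ equals $\alpha_\sigma/(1+\beta_\sigma)$. The steps of each node partition $[0,T]$, and $z^\top Gz=\eps z^\top Mz$. Hence
\begin{equation}\label{eq:gain}
\sum_\sigma\frac{\alpha_\sigma}{1+\beta_\sigma}=\eps\int_0^Tz^\top Mz\,dt .
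\end{equation}
The slacks start at $1$, and the maximum in line~4 can only raise them. Therefore $\sum_\sigma\log(1+\alpha_\sigma)\le\sum_v\log Q_v(T)$. Completed steps have $\varphi_\sigma=1$. By Lemmas~\ref{lem:scalar} and~\ref{lem:sums},
\begin{align*}
\sum_\sigma\Big(\log(1+\alpha_\sigma)-\frac{\alpha_\sigma}{1+\beta_\sigma}\Big)
&\ge\frac{\mathcal B_{\rm c}}3-2\sqrt{\mathcal E\mathcal B}-2\mathcal E\\
&\ge\frac{\mathcal B-n}{60}-(2^{-7}+2^{-15})\,\mathcal B\ \ge\ -n .
\end{align*}
Combining these three relations proves the lemma.
\end{proof}

\section{Convergence Analysis}\label{sec:conv}

\subsection{Ergodic Convergence}
The output of Algorithm~1 is the normalized time average of $z$.

\begin{theorem}\label{thm:bounded}
Let \eqref{H}, \ref{A1} and \ref{A2} hold. Then Algorithm~1 stops after $O\big(\eps^{-1}n\log\frac n{\eps\delta}\big)$ steps and returns a solution of \eqref{S}. It can be implemented with $O(\log n)$ operations per step.
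\end{theorem}
\begin{proof}
Let $\sigma$ be a full step of $v$. During $\sigma$, the number $(Hz)_v$ is at least $\exp(-J_\sigma)$ times its initial value. The integral of $z_v(Hz)_v$ over $\sigma$ is therefore at least $\theta_0\exp(-J_\sigma)/(1+\beta_\sigma)\ge\theta_0/2$. Since $z^\top Hz=(2+\eps)z^\top Mz$, we get
\[
S_{\rm full}\le\frac6{\theta_0}\int_0^Tz^\top Mz\,dt .
\]
Every step starts with $Q_\sigma<R$, so $Q_v(T)\le2R$ by \eqref{eq:e}. Lemmas~\ref{lem:count} and~\ref{lem:energy} now give
\begin{equation}\label{eq:S}
S\le2n+\frac{12\,n\,(1+\log2R)}{\theta_0\eps},\qquad\text{and hence}\qquad1+S\le\frac{25\,n\log R}{\theta_0\eps}.
\end{equation}
This holds at every execution of line~2, and every pass through the loop that does not return starts a step. So the algorithm stops within the stated bound.

From $\log R\le\sqrt R$ and \ref{A2} we obtain $1+S\le\delta R/8$. We shall use only that $1+S\le\delta R/4$. At termination, $Q=\one+r+GZ$, where $r_v$ is the total amount added to $Q_v$ by the maximum in line~4. As $Q$ stays positive, $0\le r_v\le S$, and
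\[
M^\top Z-(1+\eps)MZ=-GZ\le(1+S)\one\le\tfrac14\delta R\,\one .
\]
The node $v$ that causes termination satisfies $2\|Z\|_1\ge(GZ)_v\ge R-(1+S)\ge3R/4$. So $\|Z\|_1\ge R/4$, and $Z/\|Z\|_1$ solves \eqref{S}.

For the implementation, keep the deadlines in a binary heap and carry out the vector updates of line~1 lazily. Each of $Q_v$ and $Z_v$ is piecewise linear in $t$ between resets, and is stored as a value, a time stamp and a slope. A start of $v$ changes only the value of $Q_v$, the slope of $Z_v$, and the slopes of $Q_u$ for the neighbors $u$ of $v$. It thus costs $O(1)$ operations and one update of the heap. The output is assembled with $O(n)$ operations.
\end{proof}

\subsection{Arbitrary Sparsity Patterns}\label{sec:degree}
We now replace nodes of high degree by trees. Relative errors accumulate only along the depth of a tree, so this costs one logarithmic factor.

\begin{theorem}\label{thm:main}
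Under \eqref{H} alone, problem \eqref{S} can be solved deterministically with
\[
O\Big(\frac N\eps\,\log^2N\,\log\frac N{\eps\delta}\Big)\quad\text{operations.}
\]
\end{theorem}
\begin{proof}
Obtain $M'$ from $M$ by deleting the diagonal and all entries smaller than $\delta/2$. A solution of \eqref{S} for $(M',\eps,\delta/2)$ is a solution for $(M,\eps,\delta)$. Indeed, a diagonal entry adds at least as much to the right side as to the left, and the small entries add at most $\delta/2$ to the left side. If $M'$ has an isolated node, the corresponding unit vector is a solution. So assume that it has none. Let $V$ be its set of nodes and $h=2\lceil\log_2n\rceil$.

\emph{Construction.} Route the arcs that leave each $u\in V$ through a balanced binary tree directed away from $u$. Route the arcs that enter each $v\in V$ through a balanced binary tree directed towards $v$. The new arcs have weight one, and the original arcs keep their weights. Let $W$ be the set of new vertices. Every vertex now has at most two incoming and two outgoing arcs. Call a path \emph{inner} if all its interior vertices lie in $W$. The following properties hold.
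\begin{itemize}[itemsep=1pt]
\item There is at most one inner path from any vertex to any other. It contains at most $h$ vertices of $W$, and the product of its weights lies in $[\delta/2,1]$.
\item For $u,v\in V$, such a path exists exactly when $M'_{uv}>0$, and then the product is $M'_{uv}$.
\item Every vertex of $W$ has an inner path to a vertex of $V$.
\end{itemize}
Split each $g\in W$ into a node $g^-$ that receives its incoming arcs and a node $g^+$ that emits its outgoing arcs, and add an arc $g^-\to g^+$ of weight one. Put $v^-=v^+=v$ for $v\in V$. The resulting digraph has $n'=O(N)$ nodes and satisfies \ref{A1}. Apply Theorem~\ref{thm:bounded} to it with
\[
\eps_0=\frac\eps{2(2h+1)},\qquad\delta_0=\frac\eta{n'},\qquad\text{where }\ \eta=\frac{\delta^2}{100\,n'} .
\]
This has the stated cost. Let $w\in\Sigma^{n'}$ be the output, $z$ its restriction to $V$, and $\omega=\|z\|_1$. The number $\kappa=1+\eps_0$ satisfies $\kappa^{2h+1}\le1+\eps\le2$.

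\emph{The inequalities.} For $p\in V\cup W$, write $d(p)=\In_{p^-}(w)$ and $s(p)=\Out_{p^+}(w)$. For $v\in V$ and $g\in W$, the inequalities of \eqref{S} at the nodes $v$, $g^-$ and $g^+$ read
\begin{equation}\label{eq:three}
d(v)\le\kappa s(v)+\delta_0,\qquad d(g)\le\kappa w_{g^+}+\delta_0,\qquad w_{g^-}\le\kappa s(g)+\delta_0 .
\end{equation}
Substitute the third inequality repeatedly into $s(p)$. Each vertex is reached at most once, so
\[
s(v)\le\kappa^h\big((M'z)_v+\eta\big),\qquad s(g)\le\kappa^h(\omega+\eta).
\]
In the same way, substitute $w_{g^+}\ge d(g)/\kappa-\delta_0$ repeatedly into $d(v)$. This gives $d(v)\ge\kappa^{-h}(M'^\top z)_v-\eta$. Together with the first inequality in \eqref{eq:three},
\begin{equation}\label{eq:unroll}
(M'^\top z)_v\le\kappa^h\big(d(v)+\eta\big)\le\kappa^{2h+1}\big((M'z)_v+3\eta\big)\le(1+\eps)(M'z)_v+6\eta .
\end{equation}

\emph{The normalization.} We must show that $\omega$ is not too small. For $g\in W$, the bound on $s(g)$ gives $w_{g^-}\le2(\omega+3\eta)$. Next, apply the second inequality in \eqref{eq:three} along an inner path from $g$ to some $v\in V$. Using \eqref{eq:unroll} and $(M'z)_v\le\omega$, we get
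\[
\tfrac\delta2\,w_{g^+}\le\kappa^h\big(d(v)+\eta\big)\le2(\omega+3\eta).
\]
So every coordinate of $w$ is at most $4(\omega+3\eta)/\delta$. These coordinates sum to one, and hence $\omega\ge\delta/(4n')-3\eta\ge\delta/(5n')$. Then $6\eta/\omega\le\delta/2$. By \eqref{eq:unroll}, the vector $z/\omega$ solves \eqref{S} for $(M',\eps,\delta/2)$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Staircase Programs with Any Number of Stages}
When the sign pattern has no cycles, both kinds of error in \eqref{S} can be repaired, and all dependence on the coefficients disappears.

\begin{definition}
The \emph{sign graph} of a real matrix $A$ has one node for each row and one for each column. It has an arc from column $j$ to row $i$ if $A_{ij}>0$, and an arc from row $i$ to column $j$ if $A_{ij}<0$. We say that $A$ has \emph{depth at most $k$} if this graph is acyclic and each of its paths contains at most $k$ columns.
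\end{definition}

The matrix of \eqref{stair} has depth at most $k$.

\begin{theorem}\label{thm:acyclic}
Let $A$ have depth at most $k$, let $b,c\ge0$ and let $\eps\in(0,1]$. A deterministic algorithm either reports correctly that \eqref{P} is unbounded, or returns $x$ feasible for \eqref{P} and $y$ feasible for \eqref{D} with
\[
b^\top y\le(1+\eps)\,c^\top x .
\]
It uses $O\big(\eps^{-1}kN\log^2N\,(k\log N+\log\eps^{-1})\big)$ operations.
\end{theorem}
\begin{proof}
\emph{The network.} Give the arcs of the sign graph the weights $|A_{ij}|$. Add a source $\src$ with an arc of weight $c_j$ to each column $j$, and a sink $\snk$ with an arc of weight $b_i$ from each row $i$. Arcs of weight zero are omitted. The rows and columns are the \emph{internal} nodes. Call a vector $z\ge0$ on the nodes \emph{admissible} if $z_\src,z_\snk>0$ and $\In_v(z)\le\Out_v(z)$ for all internal $v$. This says exactly that $x_j=z_j/z_\snk$ and $y_i=z_i/z_\src$ are feasible for \eqref{P} and \eqref{D}. Their values are $\Out_\src(z)/z_\snk$ and $\In_\snk(z)/z_\src$. We therefore need an admissible $z$ with
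\begin{equation}\label{eq:target}
z_\snk\In_\snk(z)\le(1+\eps)\,z_\src\Out_\src(z).
\end{equation}
By Lemma~\ref{lem:degenerate}, we may assume that there are internal nodes and that each has an incoming and an outgoing arc. Let $\nu\ge4$ be the number of nodes, $\ell(v)$ the largest number of arcs on a path from $\src$ to $v$, and $K=\ell(\snk)-1\le2k$.

\emph{Scaling.} For a positive vector $p$, multiply the weight of each arc $u\to v$ by $p_up_v$. The new network comes from a program of the same form. A vector $z$ is admissible for it, or satisfies \eqref{eq:target}, if and only if $(p_vz_v)_v$ has the same property in the old network. Put $p_\snk=1$, and choose the other $p_v$ in reverse topological order so that the new weights satisfy
\[
\Out_v(\one)=\mu_v:=(2\nu)^{\ell(v)}\qquad(v\ne\snk).
\]
From now on we use the new weights. They are at most $\Gamma=(2\nu)^K$. An arc into $v$ has weight at most $(2\nu)^{\ell(v)-1}$, and so
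\begin{equation}\label{eq:central}
\In_v(\one)\le\mu_v/2\quad(v\text{ internal}),\qquad\In_\snk(\one)\le\nu\Gamma .
\end{equation}
In particular, $\one$ is admissible and has primal value $\mu_\src=1$.

\emph{The call to Theorem~\ref{thm:main}.} Put
\[
\eps_0=\frac\eps{4K+4},\qquad\kappa=1+\eps_0,\qquad\eta=\frac{\eps_0}{48\nu^2\Gamma^2},
\]
so that $\kappa^{2K+2}\le1+\eps\le2$. Merge $\src$ and $\snk$ into one node $*$, divide all weights by $\Gamma$, and solve \eqref{S} with the tolerances $\eps_0$ and $\eta/\Gamma$. Since $\log(\Gamma/\eta)=O(k\log N+\log\eps^{-1})$, this has the stated cost. With $z_\src=z_\snk=z_*$, the solution satisfies
\begin{equation}\label{eq:approx}
\In_v(z)\le\kappa\Out_v(z)+\eta\quad(v\text{ internal}),\qquad\In_\snk(z)\le\kappa\Out_\src(z)+\eta .
\end{equation}
Add all these inequalities and collect the terms in $z$ on the left. The coefficient of an internal $z_v$ is $\mu_v-\kappa\In_v(\one)\ge\mu_v/4\ge2$, and that of $z_*$ is at least $-2\nu\Gamma$. Hence $2(1-z_*)-2\nu\Gamma z_*\le\nu\eta\le1$, which gives
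\begin{equation}\label{eq:star}
z_*\ge\frac1{4\nu\Gamma}.
\end{equation}

\emph{Repair.} Let $z'=z+2\eta\one$. By \eqref{eq:central} and \eqref{eq:approx},
\begin{equation}\label{eq:repair}
\In_v(z')\le\kappa\Out_v(z')\quad(v\text{ internal}),\qquad\In_\snk(z')\le\kappa\Out_\src(z')+3\eta\nu\Gamma .
\end{equation}
Let $z''_v=\kappa^{\ell(v)}z'_v$. The function $\ell$ increases strictly along arcs, so for internal $v$
\[
\In_v(z'')\le\kappa^{\ell(v)-1}\In_v(z')\le\kappa^{\ell(v)}\Out_v(z')\le\Out_v(z'').
\]
Thus $z''$ is admissible. By weak duality, its dual value is at least the primal value of $\one$:
\[
1\le\In_\snk(z'')/z''_\src\le\kappa^K\In_\snk(z')/z_* .
\]
With \eqref{eq:star}, this gives $\In_\snk(z')\ge1/(8\nu\Gamma)$, and so $3\eta\nu\Gamma\le\frac12\eps_0\In_\snk(z')$. The second inequality in \eqref{eq:repair} now yields $\In_\snk(z')\le\kappa^2\Out_\src(z')$. Finally, $z'_\src=z'_\snk$ and $\Out_\src(z'')\ge\kappa\Out_\src(z')$. Therefore
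\[
z''_\snk\In_\snk(z'')\le\kappa^{2K+1}z'_\snk\In_\snk(z')\le\kappa^{2K+3}z'_\src\Out_\src(z')\le\kappa^{2K+2}z''_\src\Out_\src(z''),
\]
which proves \eqref{eq:target}. The scaling and the repair take $O(N)$ operations.
\end{proof}

\begin{example}
Consider a multicommodity flow problem on an acyclic network whose paths have at most $h$ arcs, with arbitrary gains on the arcs and arbitrary packing constraints shared by the commodities. Write conservation as ``outflow is at most supply plus inflow''. Maximizing a weighted throughput, or the common fraction of all demands that is met, is then a program of depth at most $h+1$. It is solved with $\tO(h^2N/\eps)$ operations. Arcs may also be replaced by processes with several inputs and several outputs.
\end{example}

\begin{example}
A mixed packing and covering system $Px\le p$, $Cx\ge q$ corresponds to the program $\max\{\lambda:\lambda\le1,\ \lambda q-Cx\le0,\ Px\le p,\ (x,\lambda)\ge0\}$, which has depth two. If the dual value returned is less than one, the system is infeasible. Otherwise $x/\lambda$ meets the covering constraints and exceeds the packing constraints by a factor of at most $1+\eps$. Fractional facility location is a program of the form \eqref{D}, also of depth two. In both cases Theorem~\ref{thm:acyclic} gives the cost $\tO(N/\eps)$.
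\end{example}

\subsection{General Linear Programs}
We now drop all assumptions on the signs.

\begin{theorem}\label{thm:general}
Let $A$ and $b$ have entries in $[-1,1]$, let $\rho\ge1$ and let $\eps,\delta\in(0,1]$. With $O\big(\eps^{-1}N\log^2N\log\frac{N\rho}{\eps\delta}\big)$ operations, a deterministic algorithm returns one of the following:
\begin{enumerate}[label=\textup{(\alph*)}]
\item a vector $x\ge0$ with $\|x\|_1\le3\rho$ and $Ax-b\le\eps(|A|x+|b|)+\delta\one$;
\item a vector $y\ge0$ with $y^\top(Ax-b)>0$ for all $x\ge0$ such that $\|x\|_1\le\rho$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\kappa=1+\eps/3$, $\eta=\delta/(50\rho)$ and
\[
E=\begin{pmatrix}A^+&b^-\\ \rho^{-1}\one^\top&0\end{pmatrix},\qquad
F=\begin{pmatrix}A^-&b^++\frac\delta4\one\\ 0&1\end{pmatrix},\qquad
M=\frac14\begin{pmatrix}0&E^\top\\ \kappa F&0\end{pmatrix}.
\]
The entries of $M$ lie in $[0,1]$. Theorem~\ref{thm:main}, with the tolerances $\eps/3$ and $\eta/4$, returns nonnegative vectors $u=(\bar x,\xi)$ and $w=(y,y_0)$ with $\|u\|_1+\|w\|_1=1$ and
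\begin{equation}\label{eq:EF}
Eu\le\kappa^2Fu+\eta\one,\qquad(E-F)^\top w\ge-\eta\one .
\end{equation}
Note that $\kappa^2\le1+\eps\le2$.

Suppose that $\|u\|_1\ge1/2$. The last row of the first inequality gives $\|\bar x\|_1\le\rho(2\xi+\eta)$. Hence $\xi\ge1/(12\rho)$ and $\eta/\xi\le\delta/4$. The vector $x=\bar x/\xi$ then satisfies $\|x\|_1\le3\rho$ and
\[
A^+x+b^-\le(1+\eps)(A^-x+b^+)+\tfrac34\delta\one .
\]
This implies (a).

Suppose instead that $\|w\|_1\ge1/2$. The second inequality in \eqref{eq:EF} reads
\[
A^\top y\ge-(y_0/\rho+\eta)\one,\qquad-b^\top y\ge\tfrac\delta4\|y\|_1+y_0-\eta .
\]
The latter implies $y_0\le\|y\|_1+\eta$, so $\|y\|_1\ge1/5$. For $x\ge0$ with $\|x\|_1\le\rho$, we obtain
\[
y^\top(Ax-b)\ge\tfrac\delta4\|y\|_1-(\rho+1)\eta\ge\frac\delta{20}-\frac\delta{25}>0 .\qedhere
\]
\end{proof}

The point in (a) is exactly feasible for the data $A-\eps|A|$ and $b+\eps|b|+\delta\one$. Every entry of $A$ is perturbed in proportion to its own size, and zeros stay zero. The pair \eqref{P}--\eqref{D} is covered by applying the theorem to the system $Ax\le b$, $A^\top y\ge c$, $b^\top y\le c^\top x$. Systems that have a solution with a relative margin can be solved exactly.

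\begin{corollary}
Let $A$ and $b$ have entries in $[-1,1]$, and let $\gamma,\delta\in(0,1]$ and $\rho\ge1$ be given. Suppose that some $x^\star\ge0$ with $\|x^\star\|_1\le\rho$ satisfies
\[
b-Ax^\star\ge\gamma(|A|x^\star+|b|)+\delta\one .
\]
Then a vector $x\ge0$ with $Ax\le b$ can be found with $O\big(\gamma^{-1}N\log^2N\log\frac{N\rho}{\gamma\delta}\big)$ operations.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:general} to the data $(A+\gamma|A|)/3$ and $(b-\gamma|b|-\delta\one)/3$, with the tolerances $\gamma/4$ and $\delta/6$. The point $x^\star$ excludes (b). In case (a),
\[
Ax-b+\gamma(|A|x+|b|)+\delta\one\le\tfrac\gamma4\big(2|A|x+2|b|+\delta\one\big)+\tfrac\delta2\one ,
\]
and so $Ax\le b$.
\end{proof}

\appendix
\section{Appendix}
We use the network from the proof of Theorem~\ref{thm:acyclic}, before scaling.

\begin{lemma}\label{lem:degenerate}
With $O(N)$ operations, one can either detect that \eqref{P} is unbounded, or find a subnetwork in which every internal node has an incoming and an outgoing arc. In the second case, every admissible vector of the subnetwork extends, with $O(N)$ operations, to an admissible vector of the network with the same primal and dual values. If the subnetwork has no internal node, both values are zero.
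\end{lemma}
\begin{proof}
Label the nodes in reverse topological order. The sink gets no label. An internal node is \emph{free} if all its out-neighbors are blocked, which includes the case where it has none. A node is \emph{blocked} if it has a free out-neighbor. By induction, an admissible $z$ vanishes on the blocked nodes, because a free node $w$ satisfies $\In_w(z)\le\Out_w(z)=0$. So if $\src$ is blocked, there is no admissible vector. Since $x=0$ is feasible for \eqref{P}, the program \eqref{D} is then infeasible and \eqref{P} is unbounded.

Otherwise, delete the free and the blocked nodes. Then delete the internal nodes that can no longer be reached from $\src$. Every remaining internal node has an incoming arc. It also has an unlabeled out-neighbor, and this neighbor remains.

Extend an admissible vector of the subnetwork by zero. Visit the blocked nodes $v$ in topological order, and for each one raise the value of a free out-neighbor until $\In_v\le\Out_v$. Raising a free node increases $\In$ only at blocked nodes that come later, so in the end the inequality holds at all blocked nodes. At every other deleted node $\In$ is zero, since all its in-neighbors have value zero. At the remaining nodes, including $\src$ and $\snk$, neither $\In$ nor $\Out$ has changed.
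\end{proof}

\begin{proposition}\label{prop:round}
Theorem~\ref{thm:main} holds with fixed-point numbers of $O\big(\log\frac N{\eps\delta}\big)$ bits, if the solution is returned before its division by its sum.
\end{proposition}
\begin{proof}
Round the entries of $M$ down to multiples of a power of two in $[\delta/4,\delta/2]$, and solve the rounded problem with tolerance $\delta/2$. Its solutions solve the original problem. The construction in Theorem~\ref{thm:main} adds only weights equal to one, so it remains to treat Algorithm~1. In the notation of Theorem~\ref{thm:bounded}, put $\zeta=\theta_0\eps/48$. In line~4, allow an error of at most $\zeta$ in $\log z_v$. Allow also the waiting time $\tau$ to be shortened by at most $\zeta Q_v/(Hz)_v$, while staying nonnegative. Keep the exact formulas as the definitions of $\tau_\sigma$ and $\beta_\sigma$.

Lemma~\ref{lem:count} is unaffected. The bound \eqref{eq:j} on $j_\sigma$ increases by at most $2\zeta$. Hence $j_\sigma\le9\theta_0$, the bounds \eqref{eq:e} and \eqref{eq:beta} remain true, and the bound on $j_\sigma^2$ increases by at most $\zeta$. Put $\mathcal B'=\mathcal B+\zeta S$. Then \eqref{eq:J} holds with $\mathcal B'$ in place of $\mathcal B$, and \eqref{eq:B} holds with $\mathcal B'$ in its last term. It follows that
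\[
\mathcal E\le2^{-16}\mathcal B',\qquad\mathcal B'\le n+20\,\mathcal B_{\rm c}+2\zeta S .
\]
A completed step has $\varphi_\sigma\ge1-\zeta/\theta_\sigma$, and so $\varphi_\sigma\beta_\sigma^2\ge\beta_\sigma^2-\zeta$. The two sides of \eqref{eq:gain} differ by at most $\zeta S$. Thus Lemma~\ref{lem:energy} holds with $2\zeta S$ added on the right. A full step still contributes at least $\theta_0/2$ in the proof of Theorem~\ref{thm:bounded}. The first bound in \eqref{eq:S} therefore gains a term $S/2$ on the right, and the number of steps at most doubles. We still have $1+S\le\delta R/4$, which is all that the rest of that proof uses.

Throughout the run, $1/(2R)\le z_v\le2$ and $1/2\le Q_v\le2R$. In line~4 we have $Q_v/(Hz)_v\ge1/24$. So $z_v$ and the waiting times can be rounded to a dyadic grid whose mesh is inverse polynomial in $N/(\eps\delta)$. The nonzero weights are at least inverse polynomial, so the waiting times, $t$ and $Z$ are polynomially bounded. Then $t$, $Z$ and $Q$ are maintained exactly with logarithmically many bits. The number $\theta_v$ is stored through its exponent $\log_2(\theta_0/\theta_v)\le S$.
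\end{proof}

\end{document}
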